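# The R-transform in all orders and genera for every β, and refined x–y duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove functional relations between the moments and the free cumulants of invariant random matrices, for any number of traces, at every order in 1/N, and for every β > 0. This includes the real and quaternionic cases, where we also obtain a closed formula as a finite sum over graphs on surfaces. The relations are inverted by exchanging x and y, and they solve the β-deformed loop equations of any degree. As an application we construct refined topological recursion on smooth spectral curves of arbitrary degree and genus, and prove its x–y duality for generic plane curves.

## 1. Introduction

Redelmeier [R] defined higher-order free cumulants for orthogonally and symplectically invariant matrices. They are additive over independent summands, but they are tied to moments by large Weingarten sums. To compute with them one needs the analogue of Voiculescu's R-transform, a relation between generating functions. There is one such relation for each pair (g,n), where n is the number of traces and $g\in\frac12\mathbb Z_{\ge0}$ labels the correction of relative order $N^{-2g}$.

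**Previous results.**

- For complex matrices (β = 2), the case (0,1) is due to Voiculescu [V], and (0,2) to Collins, Mingo, Śniady and Speicher [CMSS]. Borot, Charbonnier, Garcia-Failde, Leid and Shadrin [BCGLS] solved all (g,n). They conjectured that their formula exchanges x and y in topological recursion, and this was proved in [ABDKS]. The derivation in [BCGLS] uses free fermions, which are special to β = 2.
- For real matrices, Cébron and Mingo [CM] treated (½,1) combinatorially.
- For general β, Cuenca and Xu [CX] treated (0,1) and Xu [X] treated (0,2), using Dunkl operators as in [BCG]. They also use an all-order expansion from [CD]. That expansion is coefficientwise, and is not a functional relation.
- Refined topological recursion was proposed in [CE]. Its existence to all orders is known for curves of degree two and genus zero [KO, O], and is conjectured in [O] for hyperelliptic curves.

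To my knowledge, no functional relation for general (g,n), and no corresponding x–y duality, was known for β ≠ 2.

**New results.** Theorem A gives the relations for all (g,n) and all β, with their inverses. Theorem B is the graph formula for β = 1, 4. Theorem C solves the refined loop equations locally. Theorem D constructs the refined recursion in any degree and genus and proves its duality. We treat one self-adjoint matrix at a time, and we do not treat singular spectral curves, which the conjecture in [O] also covers.

## 2. Statements

### 2.1 Moments and cumulants

Put
$$\alpha=2/\beta,\quad b=\alpha-1,\quad \hbar=1/N,\quad \epsilon=b\hbar,\quad s=\alpha\hbar^2 .$$
With $\sigma_{ij}$ the transposition of $y_i$ and $y_j$, the Dunkl operators are
$$D_i=\frac{\alpha}{N}\frac{\partial}{\partial y_i}+\frac1N\sum_{j\ne i}\frac{1-\sigma_{ij}}{y_i-y_j}.$$
We use the following standard facts [Rö].

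- The $D_i$ commute. The pairing $[p,q]=(p(D)q)(0)$ on real polynomials is symmetric and positive definite.
- For $a\in\mathbb C^N$ there is a unique symmetric series $\mathcal B_a(y)$ with $\mathcal B_a(0)=1$ and $p(D)\mathcal B_a=p(a)\mathcal B_a$ for all symmetric $p$.
- For β = 1, 2, 4, $\mathcal B_a(y)$ is the invariant average of $\exp(\frac{\beta N}2\operatorname{Re}\operatorname{Tr}AY)$ over matrices $A$ with spectrum $a$. Here $Y$ has spectrum $y$.

Let $a$ be random with all moments finite. Put $F=\mathbb E\mathcal B_a$ and $t_k=\frac1N\sum_i y_i^k$. Writing cum for the classical joint cumulant, define moments $m$ and free cumulants $\kappa$ by
$$m_{k_1\dots k_n}=s^{1-n}\operatorname{cum}\Big(\tfrac1N\sum_i a_i^{k_1},\dots,\tfrac1N\sum_i a_i^{k_n}\Big),$$
$$\mathcal F:=s\log F=\sum_{n\ge1}\frac1{n!}\sum_{k_i\ge1}\kappa_{k_1\dots k_n}\prod_i\frac{t_{k_i}}{k_i}.$$
The $\kappa$ are uniquely determined for $\sum k_i\le N$. They add when independent invariant matrices are added.

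For real symmetric $A$ they are Redelmeier's vertex cumulants: $\kappa_{k_1\dots k_n}=s^{1-n}K_{k_1,\dots,k_n}(A,\dots,A)$. Indeed, the formula in [R, §4] for products of entries in terms of matrix cumulants $c$ gives $F=\sum_n\frac1{n!}\sum_k c_{k_1,\dots,k_n}\prod_i t_{k_i}/(sk_i)$. Taking the logarithm replaces $c$ by $K$.

We show in §4 that the $m$ are universal polynomials in $\hbar$ and the $\kappa$, and that this relation is invertible near $\hbar=0$. So the $m$ have a 1/N expansion to a given order if and only if the $\kappa$ do. We therefore regard both as power series in $\hbar$, and set
$$G_n=\frac{\delta_{n1}}{x_1}+\sum_k m_{k_1\dots k_n}\prod_i x_i^{-k_i-1},\qquad C_n=\delta_{n1}\frac{1-\epsilon}{y_1}+\sum_k\kappa_{k_1\dots k_n}\prod_i y_i^{k_i-1}.\tag{1}$$

### 2.2 The swap

From now on $b$ and $\alpha\neq0$ are arbitrary complex numbers, and $\hbar$ is formal.

A *curve* is a Riemann surface Σ, possibly disconnected, with holomorphic functions $x,y$ that are nonconstant on each component. Let $\mathcal M_n$ be the ring of meromorphic functions on $\Sigma^n$ that are holomorphic at the generic points of all partial diagonals. For (1) we use instead the *formal setting*. There $x=X(y)=C_1(y)|_{\hbar=0}$ and $\mathcal M_n=\mathbb C[[y_1,\dots,y_n]][y_1^{-1},\dots,y_n^{-1}]$.

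Let $\mathcal V$ be the space of sequences $f=(f_n)_{n\ge0}$ with $f_n(z;v_1,\dots,v_n)\in\mathcal M_{n+1}[[\hbar]]$ symmetric in the *spectators* $v_i$. Write $f(z;I)$ for the value at $(v_i)_{i\in I}$. The product is
$$(ff')(z;I)=\sum_{J\subset I}f(z;J)f'(z;I\setminus J).$$
Let $\mathcal V_0$ be the subring of elements independent of $z$. The $\hbar^k$ term of $f_n$ has *degree* $k+n$, and $f^{(d)}$ denotes the part of degree $d$. Elements may depend on further points of Σ as parameters. Define
$$\delta f(z;I)=f(z;z,I),\qquad \mathsf E_yf(I)=\sum_{i\in I}\partial_{y(v_i)}f(v_i;I\setminus i),$$
$$\Delta_yf(z;I)=\sum_{i\in I}\partial_{y(v_i)}\frac{f(z;I\setminus i)-f(v_i;I\setminus i)}{y(z)-y(v_i)},$$
and likewise $\mathsf E_x$ and $\Delta_x$. The operator δ is a derivation, and the others are $\mathcal V_0$-linear.

A *y-system* is an element $C\in\mathcal V_0$ with $C_0=0$, $C_n=\sum_g\hbar^{2g}C_{g,n}$ and $C_{0,1}=x$. An *x-system* $G$ is defined in the same way, with $G_{0,1}=y$. The term (g,n) has *weight* $2g+n-1$, and is *stable* if its weight is at least 2. The *loop operators* on $\mathcal V$ are
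$$\mathcal K=(\delta C)+\epsilon\,\partial_{y(z)}+s\delta+\Delta_y,\qquad \mathcal L=(\delta G)-\epsilon\,\partial_{x(z)}+s\delta+\Delta_x ,$$
where the first terms act by multiplication. The operator $V=\mathcal K-x$ raises degree. For $w\in\Sigma$ put
$$\mathsf T_wf(z)=\frac{f(z)-f(w)}{x(w)-x(z)},\qquad \langle f\rangle_w=\sum_{k\ge0}(V\mathsf T_w)^kf\,\Big|_{z=w},$$
and let $\mathsf Y(w)f=\langle yf\rangle_w$ for $f\in\mathcal V_0$. The **swap** $G$ of $C$ is defined by
$$\boxed{\ \sum_{\pi}s^{\,n-|\pi|}\prod_{J\in\pi}G_{|J|}(w_J)=\big(\mathsf Y(w_1)\cdots\mathsf Y(w_n)\,1\big)_0\ }\tag{2}$$
where π runs over the partitions of $\{1,\dots,n\}$. Write $x_i=x(w_i)$ and $y_i=y(w_i)$.

**Theorem A.**

1. *The swap is an x-system. Each $G_{g,n}$ is a universal polynomial in $b$, $\alpha$, $y_i$, $\frac{dy}{dx}(w_i)$, $(x_i-x_j)^{-1}$, $(y_i-y_j)^{-1}$, and finitely many y-derivatives of the $C_{h,l}$ at tuples drawn from $w_1,\dots,w_n$.*
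2. *For every β > 0, the moment series (1), evaluated at $x_i=X(w_i)$, are the swap of the cumulant series (1).*
3. *The swap is a bijection. Its inverse is the same construction with $x\leftrightarrow y$ and $b\to-b$.*

**Examples.** Use $y$ as coordinate, with $x=X(w)$. Put $c=C_{1/2,1}$ and $\hat C=C_{0,2}+(w_1-w_2)^{-2}$. Expanding (2) gives $G_{0,1}=w$ and
$$G_{0,2}=\frac{\hat C}{X'(w_1)X'(w_2)}-\frac1{(x_1-x_2)^2},\qquad G_{1/2,1}=-\frac c{X'}+\frac{bX''}{2X'^2}.\tag{3}$$
The first correction to the covariance and the second correction to the mean are
$$X'(w_1)X'(w_2)\,G_{1/2,2}=C_{1/2,2}-\sum_{i=1}^2\partial_i\Big[\big(c(w_i)+\tfrac b2\partial_i\big)\frac{\hat C}{X'(w_i)}\Big]-\partial_1\partial_2\frac{b}{(x_1-x_2)(w_1-w_2)},$$
$$X'G_{1,1}=-C_{1,1}+\Big[\frac{\alpha C_{0,2}(w,w)+c^2}{2X'}+\frac b2\Big(\frac c{X'}\Big)'-\frac{\alpha+3b^2}{24}\frac{X'''}{X'^2}+\frac{\alpha+5b^2}{24}\frac{X''^2}{X'^3}\Big]'.$$
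For the Gaussian ensemble, $X=w+1/w$ and $c=-b/w$. These formulas then give the known values $m_4=2+5b\hbar+(\alpha+3b^2)\hbar^2$ and $m_{2,2}=2+2b\hbar$.

### 2.3 Real and quaternionic matrices

A *clustered graph* is a ribbon graph, with twisted edges and isolated vertices allowed, whose vertices are partitioned into clusters. Each cluster carries a genus $h\in\frac12\mathbb Z_{\ge0}$. An isolated vertex has one face. We impose three conditions:

- The graph is connected once the vertices of each cluster are identified.
- If a cluster of genus 0 has only one vertex, that vertex has valence at least 3.
- The faces are labelled $1,\dots,n$.

The genus $g$ of the graph is defined by $2g-2+n=\#\text{edges}+\sum_{\text{clusters}}(2h-2+l)$, where $l$ is the size of the cluster. There are finitely many graphs for each (g,n). Automorphisms are counted as permutations of the flags and the isolated vertices.

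Choose symmetric $\Phi_{h,l}$ with $\partial_1\cdots\partial_l\Phi_{h,l}=C_{h,l}$, and write $f[\cdots]$ for divided differences. The weight wt of a graph is the product of the following factors.

- An edge between faces $i$ and $j$ contributes $-1/X[w_i,w_j]$.
- A cluster contributes $\frac12\Phi_{h,l}$, with one functional applied in each variable. For a vertex with corners in faces $i_1,\dots,i_k$, the functional is $f\mapsto2f'[w_{i_1},\dots,w_{i_k}]$. For an isolated vertex in face $i$, it is $f\mapsto f(w_i)$.

**Theorem B.** *For β = 1 and stable (g,n),*
$$G_{g,n}=2(-1)^n\,\partial_{x_1}\cdots\partial_{x_n}\sum_{\gamma}\frac{\operatorname{wt}(\gamma)}{|\operatorname{Aut}\gamma|},$$
*where the sum is over clustered graphs of genus g with n faces. The same formula holds for β = 4 if all series are expanded in $-1/(2N)$ instead of $1/N$.*

### 2.4 Loop equations and refined topological recursion

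Suppose that $(x,y):\Sigma\to\mathbb C^2$ is an injective immersion, and that $x:\Sigma\to\Omega\subset\mathbb C$ is proper of degree $r$. Let $P(\xi,\eta)=\prod_{x(z)=\xi}(\eta-y(z))$. Let $\mathcal O\subset\mathcal V$ consist of the elements that, for generic spectators, are holomorphic functions of $x(z)$. An x-system satisfies the **loop equation** if
$$\mathcal L^r1+\mathcal L^{r-1}e_1+\dots+e_r=0\quad\text{for some }e_k\in\mathcal O.\tag{4}$$
For $r=2$, with $-e_1$ the derivative of a potential, these are the loop equations of the β-ensembles [CE].

**Theorem C.** *Suppose also that y is injective. The swap of C satisfies (4) in degrees ≤ d if and only if every $C_{g,n}$ of weight ≤ d is holomorphic on $\Sigma^n$.*

Now let $x,y$ be nonconstant meromorphic functions on a compact connected Riemann surface $\bar\Sigma$, with $\deg x=r$. Choose A-cycles, and let $B$ be the fundamental bidifferential with zero A-periods. Let $\Xi\subset\mathbb P^1$ be a finite set containing ∞. Call the points over Ξ *punctures*, and let Σ be their complement. Put $x_\xi=x-\xi$ and $x_\infty=x$. Assume:

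- **(H1)** The map $(x,y):\Sigma\to\mathbb C^2$ is an injective immersion.
- **(H2)** Near each $\xi\in\Xi$, the $r$ branches of $y$ are $(c_j+o(1))\,x_\xi^{\nu}$, where the $c_j$ are distinct and $|x_\xi|^{\nu+1}$ is bounded below.

Examples are generic plane curves of any degree, and $y^2=Q(x)$ for any nonconstant polynomial $Q$ with simple roots. Write $\omega_{g,n}=G_{g,n}\,dx_1\cdots dx_n$, and take
$$\omega_{0,1}=y\,dx,\qquad \omega_{0,2}=B-\frac{dx_1dx_2}{(x_1-x_2)^2}.$$
Let $\omega_{1/2,1}$ be any form on $\bar\Sigma$ with at most simple poles and with residue $\frac b2\operatorname{ord}_q dx$ at each $q\in\Sigma$.

**Theorem D.**

1. *These terms extend to a unique x-system satisfying (4) whose stable $\omega_{g,n}$ are meromorphic on $\bar\Sigma^n$ and have, in each variable, no poles at the punctures, no residues and zero A-periods. It is computed by the residue recursion (12) below.*
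2. *Let Σ be a smooth affine plane curve whose top-degree part is $\prod_j(y-c_jx)$, with the $c_j$ distinct and nonzero. Suppose no zero of $dx$ shares a coordinate with a zero of $dy$. Let C be the system of part 1 for $(y,x,-b)$. Then its swap is the system of part 1 for $(x,y,b)$, with $\omega_{1/2,1}$ given by (3).*

## 3. First properties of the swap

**Lemma 1.** *Each $f\in\mathcal V$ has a unique decomposition $f=(x(w)-\mathcal K)\psi+e$ with $\psi\in\mathcal V$ and $e\in\mathcal V_0$, both depending on w. Moreover $e=\langle f\rangle_w$.*

*Proof.* Let $h=\sum_k(V\mathsf T_w)^kf$, so that $h=f+V\mathsf T_wh$. Then
$$(x(w)-\mathcal K)\mathsf T_wh=h-h|_{z=w}-V\mathsf T_wh=f-\langle f\rangle_w.$$
For uniqueness, take $f=0$ and let $d$ be the lowest degree occurring in ψ or $e$. Then $(x(w)-x(z))\psi^{(d)}+e^{(d)}=0$. Setting $z=w$ gives $e^{(d)}=0$, and hence $\psi^{(d)}=0$. ∎

Write $\mathsf Y_I=\prod_{i\in I}\mathsf Y(w_i)$, in increasing order of $i$. Formula (2) says that $e^{G/s}(I)=s^{-|I|}(\mathsf Y_I1)_0$. Define $\mathcal S$ on $\mathcal V_0$ and $\mathcal T$ on $\mathcal V$ by
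$$(e^{G/s}\,\mathcal Sf)(I)=s^{-|I|}(\mathsf Y_If)_0,\qquad (\mathcal Tf)(w;I)=(\mathcal S\langle f\rangle_w)(I).$$
Symmetry in the $w_i$ will be proved in §5. By Lemma 1,
$$\mathcal T1=1,\qquad \mathcal T|_{\mathcal V_0}=\mathcal S,\qquad \mathcal T\mathcal K=x\mathcal T.\tag{5}$$

**Lemma 2.** *Neither G nor $\mathcal Sf$ contains negative powers of $\hbar$. For $(g,n)\ne(0,1)$,*
$$G_{g,n}\prod_i dx_i=(-1)^nC_{g,n}\prod_i dy_i+(\text{terms involving only }C_{h,l}\text{ of lower weight}).\tag{6}$$

*Proof.* As in [ABDKS], we swap one point at a time. Let $\tau_i$ be commuting variables with $\tau_i^2=0$, and let $S\in\mathcal V_0[\tau]$ vanish at $\tau=0$. Then $e^{-S/s}\mathcal Ke^{S/s}=\mathcal K+(\delta S)$. Hence
$$\Big(1+\frac{\tau_i}s\mathsf Y(w_i)\Big)e^{S/s}=e^{S'/s},\qquad S'=S+\tau_i\,\mathsf Y^{C+S}(w_i)1,$$
where $\mathsf Y^{C+S}$ is built from $C+S$. This step introduces no negative powers of $\hbar$.

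Apply it for $i=n,\dots,1$. Starting from $S=0$, the coefficient of $\tau_1\cdots\tau_n$ in the final $S_0$ is $G_n$. Starting from $S=\tau_0f$, the coefficient of $\tau_0\cdots\tau_n$ is $(\mathcal Sf)_n$.

Now give each $\tau_i$ degree 1. For $d\ge1$, the degree-$d$ part of $\mathsf Y^{C+S}(w)1$ is
$$-\tfrac{dy}{dx}(w)\,\big(\delta(C+S)\big)^{(d)}\big|_{z=w}$$
plus terms involving only lower-degree parts of $\delta(C+S)$. Induction gives (6). ∎

This computes each $G_{g,n}$ by finitely many products, derivatives, divided differences and restrictions to diagonals. That proves Theorem A(1), apart from symmetry.

## 4. Proof of Theorem A(2)

Let $\Lambda=\mathbb C[[\hbar,t_1,t_2,\dots]]$ and $\delta_v=\sum_kkv^{k-1}\partial_{t_k}$. The formula $f_n=\delta_{v_1}\cdots\delta_{v_n}f|_{t=0}$ identifies the ring $\Lambda[[y]]$ with the elements of the formal $\mathcal V$ whose components are power series. Under this identification δ is $\delta_y$, and
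$$\Delta_y\,y^k=\sum_{l=1}^{k-1}t_l\,y^{k-1-l},\qquad \mathsf E_y\,y^k=t_k\ \ (k\ge1),\qquad \mathsf E_y1=0.$$
Put $\Delta_0f=(f-f|_{y=0})/y$, and
$$\mathsf L=(\delta\mathcal F)+\epsilon\partial_y+s\delta+\Delta_y+\Delta_0,\qquad \mathsf Ef=\mathsf E_yf+f|_{y=0}.$$
This is the Dunkl operator at infinity of Sergeev and Veselov [SV], conjugated by $F=e^{\mathcal F/s}$. At finite $N$ the chain rule gives
$$D_i\big(f(y_i;t)F\big)=(\mathsf Lf)(y_i;t)\,F,\qquad \frac1N\sum_if(y_i;t)=\mathsf Ef.$$
The coefficient $\epsilon=\alpha/N-1/N$ arises from adding and subtracting the term $j=i$ in the sum defining $D_i$. Since $\mathbb E\,p(a)=[p,F]$ for symmetric $p$,
$$\sum_\pi s^{n-|\pi|}\prod_{J\in\pi}m_{k_J}=\big(\mathsf E\mathsf L^{k_1}\cdots\mathsf E\mathsf L^{k_n}1\big)_0.\tag{7}$$

The key identity is
$$\mathcal K(y\psi)=y\,\mathsf L\psi+\mathsf E\psi.\tag{8}$$
It follows from these four formulas:
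$$\delta C=\frac{1-\epsilon}y+\delta\mathcal F,\quad \partial_y(y\psi)=y\partial_y\psi+\psi,\quad \Delta_y(y\psi)=y\Delta_y\psi+\mathsf E_y\psi,\quad \psi=y\Delta_0\psi+\psi|_{y=0}.$$

Given $h\in\Lambda[[y]]$, put $\psi=\sum_{k\ge0}X(w)^{-k-1}\mathsf L^kh$. This is a power series in $w$, because $1/X(w)\in w\,\mathbb C[[w]]$. By (8),
$$yh=(X(w)-\mathcal K)(y\psi)+\mathsf E\psi.$$
This equation is an analogue of the master loop equation of the two-matrix model; compare [BEMP]. By Lemma 1,
$$\langle yh\rangle_w=\sum_{k\ge0}X(w)^{-k-1}\,\mathsf E\mathsf L^kh.\tag{9}$$
So $\mathsf Y(w)=\sum_kX(w)^{-k-1}\mathsf E\mathsf L^k$ on Λ. The term $k=0$ accounts for the term $1/x$ in $G_1$. Thus (2) is the generating series of (7), which proves A(2). ∎

We can now justify the claim about expansions in §2.1. By (7) and Lemma 2, each $m_k$ is a polynomial in $\hbar$ and the $\kappa$, homogeneous for the grading by $\sum k_i$. At $\hbar=0$, formula (6) and $w=1/x+\cdots$ show that $m_k-\kappa_k$ involves only cumulants with fewer indices or with smaller $\sum k_i$. Hence each $\kappa_k$ is a polynomial in the $m$, with coefficients rational in $\hbar$ and regular at 0.

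## 5. Intertwining and inversion

**Proposition 3.** *On every curve:*

- *(a) G and $\mathcal Sf$ are symmetric.*
- *(b) $\mathcal Ty=\mathcal L\mathcal T$ and $\mathcal S\mathsf E_y=-\mathsf E_x\mathcal T$.*
- *(c) If C is varied infinitesimally by f at fixed y, then G varies by $\mathcal Sf$ at fixed x.*

*Proof.* We first work in the formal setting at finite $N$, with arbitrary numerical $\kappa$. Put $\rho_x(a)=\frac1N\sum_j(x-a_j)^{-1}$, expanded in $1/x$, and $\rho_I=\prod_{i\in I}\rho_{x_i}$. By (9), for $f\in\Lambda$ and $h\in\Lambda[[y]]$,
$$(\mathsf Y_If)_0=[\rho_I,fF],\qquad \big(\mathsf Y_I\langle yh\rangle_w\big)_0=\frac1N\sum_j\Big[\frac{\rho_I}{x-a_j},\,h(y_j;t)F\Big].$$
The first formula gives (a). It also gives (c), since $F$ varies by $fF/s$.

Because the pairing is symmetric, multiplying its second argument by $y_j$ is the same as applying $D_j$ to its first argument. Directly,
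$$D_j\frac{\rho_I}{x-a_j}=(\rho_x-\epsilon\partial_x)\frac{\rho_I}{x-a_j}+s\sum_{i\in I}\rho_{I\setminus i}\,\partial_{x_i}\frac{(x-a_j)^{-1}-(x_i-a_j)^{-1}}{x-x_i}.$$
So, for $f=yh$,
$$e^{G/s}\,\mathcal T(yf)=(s\delta-\epsilon\partial_x+\Delta_x)\big(e^{G/s}\,\mathcal Tf\big)=e^{G/s}\,\mathcal L\mathcal Tf.$$
After clearing powers of $s$, each coefficient of these identities is polynomial in $\epsilon$, $s$ and the data. The points $(\epsilon,s)=((\alpha-1)/N,\alpha/N^2)$ are Zariski dense. So the identities hold for all $\epsilon$ and $s$.

Now take any curve. Fix one coefficient of one of these identities, and a generic tuple of points. Their $x$-values are distinct, and their $y$-values are distinct and nonzero. In the coordinate $y$, both sides depend only on finite jets of finitely many coefficients of $C$ and $f$, at tuples drawn from these points.

By Hermite interpolation and symmetrization, these jets are realized by a system (1) with finitely many nonzero $\kappa$, and by polynomial $f$ or $h$. For such data both sides are rational functions. We have shown that their expansions at the origin agree, so they are equal. The identity therefore holds at the chosen tuple, and hence everywhere.

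Finally, $[\mathcal K,y]=\epsilon+\mathsf E_y$ and $[\mathcal L,x]=-\epsilon+\mathsf E_x$. With (5) and $\mathcal Ty=\mathcal L\mathcal T$, this gives the second identity in (b). ∎

**Proof of Theorem A(3).** Let $\mathsf X(w)$ be the analogue of $\mathsf Y(w)$ built from $\mathcal L$. For $f\in\mathcal V_0$ put
$$\mathsf A(w)f=\mathcal Kf|_{z=w}=\big((\delta C)f+s\delta f\big)\big|_{z=w}.$$
Then $\mathcal Kf=(y(w)-y)h+\mathsf A(w)f$ for some $h\in\mathcal V$. Applying $\mathcal T$, with $w$ as a parameter, gives
$$x\,\mathcal Sf=(y(w)-\mathcal L)\mathcal Th+\mathcal S\mathsf A(w)f.$$
Lemma 1 for $\mathcal L$ now shows that $\mathsf X(w)\mathcal S=\mathcal S\mathsf A(w)$. Since $\mathcal S1=1$ and $(\mathcal Sf)_0=f_0$,
$$\big(\mathsf X(w_1)\cdots\mathsf X(w_n)1\big)_0=\big(\mathsf A(w_1)\cdots\mathsf A(w_n)1\big)_0=\sum_\pi s^{n-|\pi|}\prod_{J\in\pi}C_{|J|}(w_J).$$
So the dual swap of $G$ is $C$. Exchanging $x$ and $y$ gives the other composition. These are universal identities between jets, so they also hold in the formal setting. ∎

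## 6. Proof of Theorem B

The proof is a Kontsevich-type expansion; compare [BCEG] for the orientable case. It suffices to treat finitely many nonzero $\kappa$, each a real polynomial in $\hbar$. Multiply them all by a parameter $u$. For fixed $N$, define $\mathbb E\,p(a)=[p,F]$ on symmetric polynomials. This functional has moments (7). It satisfies $\mathbb E\mathcal B_a=F$, because the pairing is nondegenerate.

Let $\mathbf x=\operatorname{diag}(x_1,\dots,x_M)>0$ with $M\le N$, and let $Z$ be a standard real Gaussian $N\times M$ matrix. As a series in $a$, the product $\prod_i\det(1-A/x_i)^{-1/2}$ is the average over $Z$ of $\mathcal B_a(Z\mathbf x^{-1}Z^T/N)$. This argument has the same power sums as the Wishart matrix $Y=\mathbf x^{-1/2}Z^TZ\mathbf x^{-1/2}/N$. Hence, order by order in $u$,
$$\mathbb E\prod_i\det(x_i-A)^{-1/2}=c_{N,M}\int_{Y>0}e^{-\frac N2\operatorname{Tr}\mathbf xY}\det Y^{(N-M-1)/2}F(Y)\,dY.$$

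The logarithm of the left side is
$$\sum_{g,n}\frac{(-1)^nN^{2-2g-n}}{2\,n!}\sum_{i_1,\dots,i_n}\Gamma_{g,n}(x_{i_1},\dots,x_{i_n}),\qquad\text{where }\partial_1\cdots\partial_n\Gamma_{g,n}=G_{g,n}.$$
In terms of the eigenvalues $y_j$ of $Y$, the logarithm of the integrand is
$$-\frac N2\operatorname{Tr}\mathbf xY+\sum_{h,l}\frac{N^{2-2h-l}}{2\,l!}\sum_{j_1,\dots,j_l}\Phi_{h,l}(y_{j_1},\dots,y_{j_l}).$$
Here $\det Y^{-M/2}$ is absorbed by adding $-\log y_1-\log y_2$ to $\Phi_{0,2}$. The choice of primitives does not affect the theorem. Changing it alters a graph's weight only by terms independent of the variable of some isolated vertex.

For small $u$ the leading action has a nondegenerate maximum at $W=\operatorname{diag}(w_i)$, where $X(w_i)=x_i$. Laplace's expansion on a fixed small ball about $\mathbf x^{-1}$ is uniform in $u$ and may be differentiated in $u$. In each Taylor coefficient at $u=0$, the complement of the ball contributes an exponentially small relative error. So the integral may be replaced by its Feynman expansion at $W$.

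Put $Y=W+H$. The vertices and the propagator are given by
$$\operatorname{Tr}f(W+H)=\sum_if(w_i)+\sum_{k\ge1}\frac1{2k}\sum_{i_1,\dots,i_k}2f'[w_{i_1},\dots,w_{i_k}]\,H_{i_1i_2}\cdots H_{i_ki_1},$$
$$\langle H_{ij}H_{kl}\rangle=-\frac{\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}}{N\,X[w_i,w_j]}.$$
By Wick's theorem, the terms of negative order in the logarithm form the sum over clustered graphs of $N^{2-2g-n}\operatorname{wt}/(n!\,|\operatorname{Aut}|)$. In this sum each face carries an index running from 1 to $M$.

Fix a negative power of $N$. Repeat each $x_i$ with multiplicity $M_i$, and differentiate in $x_1$ to remove $c_{N,M}$. Both sides are then polynomials in the $M_i$. Comparing coefficients of $M_1\cdots M_n$ and taking the remaining derivatives gives the theorem for small $u$. Both sides are rational in $(w,u)$, so it holds at $u=1$.

For β = 4 we have $(\epsilon,s)=(-\frac1{2N},\frac1{2N^2})$. These are the real values with $N$ replaced by $-2N$. ∎

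## 7. Local theory of the loop equation

The *x-divisors* in $\Sigma^n$ are the sets $\{dx(z_i)=0\}$ and the closures of $\{x(z_i)=x(z_j),\ z_i\ne z_j\}$. The *y-divisors* are defined likewise.

### 7.1 Reformulation

Because the curve is smooth, $dx/P_y$ is a nowhere vanishing holomorphic form. By Weierstrass division, each holomorphic function on Σ is uniquely $\sum_{k=1}^ry^{r-k}\phi_k(x)$ with the $\phi_k$ holomorphic. Write (4) as
$$u_0=1,\qquad u_k=\mathcal Lu_{k-1}+e_k,\qquad u_r=0.$$
In degree 0 this identifies the $e_k^{(0)}$ with the coefficients of $P$. In degree $d\ge1$ it reads
$$P_y\,(\delta G)^{(d)}+\sum_ky^{r-k}e_k^{(d)}=R^{(d)},\tag{10}$$
where $R^{(d)}$ is determined by the lower degrees. In particular $G$ determines the $e_k$, by interpolation along the fibres of $x$. If the lower terms have poles only on x-divisors, then so does $R^{(d)}$.

For (g,n) of weight $d$, let $\varrho_{g,n}(z;z_2,\dots,z_n)$ be the corresponding coefficient of $R^{(d)}/P_y$, multiplied by $dx\,dx_2\cdots dx_n$. Given the lower degrees, (10) says exactly this:

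> (∗) For generic spectators, $\omega_{g,n}-\varrho_{g,n}$ is holomorphic in $z\in\Sigma$.

The loop equation is invariant under the shear $y\mapsto y+cx$, which replaces $\mathcal L$ by $\mathcal L+cx$. To see this, put $\mathcal N_k=\sum_{j\le k}\mathcal L^j\mathcal O$. The relation $x\mathcal L=\mathcal Lx+\epsilon-\mathsf E_x$ gives $x\mathcal N_k\subset\mathcal N_k$. Hence the shear changes neither the $\mathcal N_k$ nor the class of $\mathcal L^r1$ modulo $\mathcal N_{r-1}$. The same holds up to any given degree.

### 7.2 Proof of Theorem C

Suppose $C$ is holomorphic in weights ≤ d. By (6) we may set the other terms to zero. Since $y$ is injective, $\mathcal K$ preserves holomorphy.

Let $\phi(\xi)\in\mathcal V_0$ be holomorphic in the spectators and in $\xi\in\Omega$. Dividing by $\xi-x$, degree by degree, gives
$$\phi(\xi)=(\xi-\mathcal K)\psi(\xi)+\hat\phi.$$
Here ψ and $\hat\phi$ are holomorphic, $\hat\phi$ is independent of ξ, and $\hat\phi=\phi(x)+(\text{higher degrees})$. Apply $\mathcal T$, use (5), and set $\xi=x$. This gives $\mathcal T\hat\phi=(\mathcal S\phi(\xi))|_{\xi=x}\in\mathcal O$.

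By Weierstrass division, again degree by degree, there are $\phi_k$ with $y^r+\sum_ky^{r-k}\hat\phi_k=0$. Applying $\mathcal T$ and Proposition 3(b) gives (4), with $e_k=\mathcal T\hat\phi_k$.

For the converse, use induction on $d$. Let $\tilde C$ be the truncation of $C$ to weights below $d$, which is holomorphic. Its swap $\tilde G$ satisfies (4) and agrees with $G$ below weight $d$. By (6) and (∗), each $C_{g,n}$ of weight $d$ is holomorphic in its first variable when the others are generic. So each component of its polar divisor is invariant under moving the first variable. By symmetry it is invariant under moving every variable, so the polar divisor is empty. ∎

### 7.3 Exactness

Call a form on $\Sigma^n$ *exact* if it equals $d_1\cdots d_n\Phi$ with $\Phi\in\mathcal M_n$. Let $\mathcal D_y\subset\mathcal V$ consist of the $f$ with $f_n=\partial_{y(v_1)}\cdots\partial_{y(v_n)}\Phi_n$ for some $\Phi_n\in\mathcal M_{n+1}[[\hbar]]$. Define $\mathcal D_x$ likewise.

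**Lemma 4.** *On any curve, suppose that $\delta C\in\mathcal D_y$.*

- *(a) Then $\delta G\in\mathcal D_x$ and $\mathcal T\mathcal D_y\subset\mathcal D_x$.*
- *(b) If all stable forms $C_{h,l}\prod dy_i$ are exact, then all stable $\omega_{g,1}$ are exact. If $x\,dy$ is also exact, then all stable $\omega_{g,n}$ are exact.*

*Proof.* (a) Let $f$ have the single component $f_l=\partial_{y(v_1)}\cdots\partial_{y(v_l)}\Phi$, with Φ symmetric in the spectators. Put $\mathsf R(q)=(y(q)-\mathcal L)^{-1}$, expanded in powers of $\mathcal L-y$. We claim that
$$\mathcal Tf=\frac{(-1)^l}{l!}\sum\operatorname{Res}\ \Phi(q_0;q_1,\dots,q_l)\,\big(\mathsf R(q_0)\mathsf E_x\mathsf R(q_1)\cdots\mathsf E_x\mathsf R(q_l)1\big)\prod_j dy(q_j),\tag{11}$$
where the residue in each $q_j$ is taken at $z$ and at the spectators.

If Φ is a polynomial in $y$ with coefficients $c_k$, then $f=\frac1{l!}\sum_kc_k\,y^{k_0}\mathsf E_yy^{k_1}\cdots\mathsf E_yy^{k_l}1$. In this case (11) follows from Proposition 3(b). The general case follows by interpolating finite jets of Φ.

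The ring $\mathcal D_x$ contains the functions of $z$ and is stable under $\partial_x$, δ, $\Delta_x$ and $\mathsf E_x$. Derivatives in the spectators commute with the residues in (11). Apply (11) to the identity $\mathcal T(\delta C)=\mathcal T\mathcal K1=x$. In degree $d\ge1$, this expresses $\frac{dx}{dy}(\delta G)^{(d)}$ by these operations in terms of lower parts of $\delta G$. By induction $\delta G\in\mathcal D_x$. Then (11) gives $\mathcal T\mathcal D_y\subset\mathcal D_x$.

(b) Rescale each $C_{h,l}$ by $\lambda^{2-2h-l}$, so that $x$ becomes $\lambda x$. The part of $\mathcal K$ that raises degree by $k$ is multiplied by $\lambda^{1-k}$. Hence $G_{g,n}(w)$ is multiplied by $\lambda^{2-2g-2n}$. Differentiate at $\lambda=1$ and use Proposition 3(c):
$$(2-2g-n)\,G_{g,n}=\big(\mathsf E_x(x\,\delta G)+\mathcal Sf\big)_{g,n},\qquad f_l=\sum_h(2-2h-l)\hbar^{2h}C_{h,l}.$$

The terms (0,2) and (½,1) do not occur in $f$. So if $x\,dy$ is exact, then $f=\mathsf E_y\psi$ with $\psi\in\mathcal D_y$. The right side is then a coefficient of $\mathsf E_x(x\,\delta G-\mathcal T\psi)$, which gives an exact form by (a).

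For $n=1$, only the germ of $\int x\,dy$ at $w_1$ enters. Changing this germ by a constant changes $\mathcal T\psi$ only in degree 0. So exactness of $x\,dy$ is not needed when $n=1$. ∎

If $y$ is injective and the given primitives are holomorphic, the primitives constructed here have poles only on x-divisors.

## 8. Proof of Theorem D

### 8.1 Existence and uniqueness

Uniqueness follows from (∗), since a holomorphic form with zero A-periods vanishes.

For existence we use *charts*. A chart is a set $U=x^{-1}(\Omega')$, where Ω′ is a finite union of small discs, such that some $y+cx$ is injective on $U$. By (H1), every finite subset of Σ lies in a chart. By (3), Theorem C and shear invariance, the initial terms satisfy (4) in degrees ≤ 1 on every chart. Hence they do so on Σ.

Let $d\ge2$. Assume that the terms of weight below $d$ have been constructed, with poles in $\Sigma^l$ only on x-divisors. Fix (g,n) of weight $d$.

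**Step 1: local symmetric solutions.** On a chart $U$, shear $y$ and take the inverse swap. By Theorem C it is holomorphic in weights below $d$. Truncate it there and swap back. This gives a *symmetric* form $\tilde\omega$ on $U^n$ satisfying (∗). The chart is a union of discs, so Lemma 4 gives $\tilde\omega=d_1\cdots d_n\Gamma$, where Γ has poles only on x-divisors. In particular $\varrho_{g,n}$ has no residues at points $z\in\Sigma$.

**Step 2: the recursion.** Define
$$\omega(z_1;z_2,\dots,z_n)=\sum_{q\in\Sigma}\operatorname*{Res}_{z=q}\Big(\int_q^zB(z_1,\cdot)\Big)\,\varrho_{g,n}(z;z_2,\dots,z_n),\tag{12}$$
where $q$ runs over the poles of $\varrho_{g,n}$. This form is meromorphic on $\bar\Sigma^n$ and symmetric in $z_2,\dots,z_n$. In the variable $z_1$ it satisfies (∗) and all the normalizations.

Take a chart containing all the $z_i$ and all zeros of $dx$ in Σ. By the residue theorem,
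$$\omega=\tilde\omega-\frac1{2\pi i}\oint B(z_1,z)\,d_2\cdots d_n\Gamma(z,z_2,\dots,z_n),\tag{13}$$
where the contour is the boundary of a slightly smaller chart. So on $\Sigma^n$ the form ω is locally exact and has poles only on x-divisors. It remains to show that ω is symmetric in $z_1$ and $z_2$.

**Step 3: ω has no pole in $z_2$ at the punctures.** Fix $\xi\in\Xi$ and put $x_\xi=\lambda\tilde x$. Let $\lambda\to0$, or $\lambda\to\infty$ if $\xi=\infty$. We use two regions.

- The *near region* $\{1<|\tilde x|<2\}$ is a fixed union of annuli, with local coordinate $\tilde x$.
- The *far region* is the preimage of a fixed relatively compact open subset of $x(\Sigma)$ that contains the critical values.

Treat spectators as differentials. Call a quantity *bounded* if, on products of these regions, it is locally bounded off the x-divisors, uniformly in λ. The forms $\omega_{0,2}$ and $\omega_{1/2,1}$ are bounded. We add to the induction hypothesis that the stable forms of weight below $d$ are bounded.

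Some terms of $\Delta_xu_{k-1}$ contain $u_{k-1}(v_i)$ with $z$ and $v_i$ in different regions. These terms are holomorphic functions of $x(z)$, and we absorb them into $e_k$. This changes neither the $u_k$ nor the principal parts of $\varrho_{g,n}$.

On the near region, divide $\mathcal L$ by $\lambda^\nu$, and divide $u_k$ and $e_k$ by $\lambda^{k\nu}$. Then $\mathcal L$ becomes $\lambda^{-\nu}y+\lambda^{-\nu-1}\tilde V$, where $\tilde V$ is the degree-raising part written in the coordinate $\tilde x$. By (H2), $\lambda^{-\nu-1}$ is bounded, and the branches of $\lambda^{-\nu}y$ are bounded and separated.

By induction on degree, the $u_k$ and $e_k$ are bounded on both regions in degrees below $d$. Indeed, Cauchy's estimates control the operators. Interpolation controls $e_k$ away from the critical values and the $x(v_i)$, and the maximum principle controls it at those points. Consequently the modified $\varrho_{g,n}$ is bounded: on the near region, the factor $\lambda^{\nu+1}$ from undoing the scaling cancels the factor in front of $\tilde V$.

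Compute (12) on small circles. This shows that ω is bounded where the $x(z_i)$ are distinct and noncritical. By the maximum principle it is also bounded near the diagonals. So the added hypothesis propagates.

Now let only $z_2$ be near. The residues in (12) at near points tend to 0, because $\int_q^zB(z_1,\cdot)\to0$. The residues at far points depend on $z_2$ linearly, through $dx_2/(x-x_2)^2$ and through lower forms $\omega_{h,l}$ with $l\ge2$. These are holomorphic at the punctures, so they tend to 0 in the coordinate $\tilde x$. Thus $\omega=o(1)\,dx_\xi/x_\xi$ in $z_2$, which excludes a pole.

**Step 4: ω has zero A-periods in $z_2$.** Fix generic $z_3,\dots,z_n$. Let $Q\subset\Sigma$ consist of the zeros of $dx$ and the fibres of $x$ through these points. Put $\pi_j(z_1)=\oint_{z_2\in A_j}\omega$. Since ω has no residues in $z_2$, the cycle can be moved freely. So $\pi_j$ is meromorphic, with poles only in $Q$.

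Its principal parts are those of $\oint_{z_2\in A_j}\varrho_{g,n}$. By induction in (10), $z_2$ enters each term of $\varrho_{g,n}$ either under a total derivative, or as one argument of a lower $\omega_{h,l}$ with $l\ge2$. So this integral vanishes, and $\pi_j$ is holomorphic.

The two integrations in $\oint_{A_k}\pi_j$ may be exchanged. To see this, cut both cycles into short arcs with generic endpoints. By local exactness, each product of arcs contributes the alternating sum of a primitive at its four corners, in either order of integration. Therefore $\pi_j$ has zero A-periods, and $\pi_j=0$.

**Step 5: symmetry.** Let $\Theta=\omega(z_1;z_2,\dots)-\omega(z_2;z_1,\dots)$. Since $\tilde\omega$ is symmetric, near any point of $\Sigma^2$ we have
$$\Theta=(\omega-\tilde\omega)(z_1;z_2,\dots)-(\omega-\tilde\omega)(z_2;z_1,\dots).$$
By (13), the first term has poles only along $z_2\in Q$, and the second only along $z_1\in Q$.

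Hence each polar Laurent coefficient of Θ at a point $z_1\in Q$ is holomorphic in $z_2\in\Sigma$. By Steps 3 and 4 it is holomorphic on $\bar\Sigma$ with zero A-periods, so it vanishes. Then Θ is holomorphic in $z_1$ with zero A-periods, so $\Theta=0$. Setting $\omega_{g,n}=\omega$ completes the induction. ∎

### 8.2 Duality

Let $G$ be the swap of $C$. By (3) it has the stated initial terms. By Theorem A(1) it is meromorphic on $\bar\Sigma^n$, and its poles in $\Sigma^n$ lie on x- and y-divisors. We check the three properties that characterize the system of part 1.

*Loop equation.* By hypothesis, a generic point of a y-divisor lies in some $U^n$, where $U$ is a $y$-preimage of small discs and $x$ is injective on $U$. Theorem C with $x$ and $y$ exchanged shows that $G$ is holomorphic there. So $G$ has poles only on x-divisors.

Similarly, a generic point of an x-divisor lies in some $U^n$, where $U$ is a chart on which $y$ is injective. There $C$ is holomorphic, so (4) holds on $U$ by Theorem C. By induction, (∗) holds on Σ in every degree.

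*Periods.* Let γ be an A-cycle or a small loop around a puncture, and restrict to an annulus around γ. The stable forms of $C$ are locally exact and have zero γ-periods. Iterated integration from generic base points shows that they are exact on the annulus. In the same way, $\delta C\in\mathcal D_y$ there. So the stable $\omega_{g,n}$ have zero γ-periods, by Lemma 4(a) for $n\ge2$ and by Lemma 4(b) for $n=1$.

*Punctures.* Let $p$ be a puncture. Both $x$ and $y$ have simple poles at $p$. Fix generic $w_2,\dots,w_n$, and let $w_1$ be near $p$. Let $\mathcal H$ consist of the elements that are holomorphic at all tuples drawn from $p,w_2,\dots,w_n$ and vanish whenever a spectator equals $p$.

Each $\mathsf T_{w_i}$ preserves $\mathcal H$, and $\mathsf T_{w_i}y\in\mathcal H$. Each term of $V$ maps $\mathcal H$ to elements of $\mathcal H$ that vanish at $z=p$. Hence $\big(\prod_i(\mathsf Y(w_i)-y_i)\,1\big)_0$ vanishes at $w_1=p$. By (2), so does $G_{g,n}$ for $(g,n)\ne(0,1)$. Thus $\omega_{g,n}$ has at most a simple pole at $p$.

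By induction on the weight, a stable $\omega_{g,n}$ differs from the form of part 1 by a form that is holomorphic on $\Sigma^n$. This difference has at most simple poles at the punctures, zero residues there, and zero A-periods. It therefore vanishes. ∎
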